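\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\topic}[1]{\bigskip\noindent\textsf{\textbf{#1}}}

\begin{document}
\title{Almost All Matroids are Asymmetric\\ and Within One Step of Paving}
\author{Claude}
\date{Autonomous unpublished manuscript}
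\maketitle

\begin{abstract}
This paper determines, up to one element, the size of the smallest circuit of a typical matroid. A conjecture going back to Crapo and Rota predicts that almost every matroid on $n$ elements is paving: if its rank is $r$, it has no circuit with fewer than $r$ elements. Here $r\sim n/2$, and the best known lower bound on the size of a circuit was of order $\log n$. We prove that almost every matroid has no circuit with fewer than $r-1$ elements and no hyperplane with more than $r+1$ elements.

We deduce the conjecture of Mayhew, Newman, Welsh, and Whittle that almost every matroid has a trivial automorphism group. We also show that, on almost every matroid, each valuative invariant is an affine function of the same four numbers. The paving conjecture itself, which asks for $r$ in place of $r-1$, remains open.
\end{abstract}

\section{Introduction}

\subsection{Valuations on matroids}

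Many matroid invariants obey inclusion-exclusion when a matroid polytope is subdivided into smaller ones. Derksen and Fink \cite{DF} identified the universal invariant with this property. Ardila and Sanchez \cite{AS} showed that the property is compatible with the Hopf monoid of generalized permutahedra, and so obtained a long list of valuations, including the Kazhdan--Lusztig polynomial, the volume polynomial, and the motivic zeta function.

Valuativity is useful because it allows one to compute. When the polytope of a matroid is obtained from the hypersimplex by a few kinds of cuts, every valuative invariant has a short formula. Ferroni and Schr\"oter \cite{FS} developed this method for a class that contains the paving matroids. It underlies much recent work on paving and sparse paving matroids; see for example \cite{EMPV,Wang,XZ}. The significance of such results depends on the belief that a typical matroid is of this kind.

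\medskip
\noindent\textbf{Question.} How close is a typical matroid to a uniform matroid, and what can valuations detect about it?

\subsection{Almost all matroids}

Let $m(n)$ be the number of matroids on $[n]=\{1,\dots,n\}$, and let $m(n,r)$ be the number of those of rank $r$. A property holds for \textbf{almost every} matroid if the number of matroids on $[n]$ that lack it is $o(m(n))$. All logarithms are in base $2$.

A matroid of rank $r$ is \textbf{paving} if all its circuits have at least $r$ elements, and \textbf{sparse paving} if its dual is paving too. Crapo and Rota \cite{CR} suggested that paving matroids predominate. Mayhew, Newman, Welsh, and Whittle \cite{MNWW} made the following two conjectures, among others:

\smallskip
$\bullet$ Almost every matroid is paving, and hence sparse paving.

$\bullet$ Almost every matroid is \textbf{asymmetric}: its only automorphism is the identity.
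\smallskip

\noindent Almost every matroid has rank close to $n/2$, so the first conjecture predicts that its \textbf{girth}, the size of its smallest circuit, is close to $n/2$. To our knowledge, the best lower bound has been $\Omega(\log n)$, due to Pendavingh and van der Pol \cite{PP2}.

\subsection{The structure of a typical matroid}

Call two $r$-subsets of $[n]$ \textbf{adjacent} if they share $r-1$ elements. A \textbf{non-basis} of a matroid of rank $r$ is a dependent $r$-set. A \textbf{cluster} is a connected component of the graph of non-bases. A matroid is sparse paving exactly when each of its clusters has one member.

\topic{The paving conjecture up to one element.} Our main result controls all the clusters of a typical matroid.

\begin{maintheorem}\label{thm:A}
Almost every matroid on $[n]$ has the following properties, where $r$ is its rank.
\begin{enumerate}
\item Every circuit has at least $r-1$ elements, and every hyperplane has at most $r+1$ elements.
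\item Every non-basis has rank $r-1$.
\item Every cluster has fewer than $60\,n^2/\log n$ members.
\end{enumerate}
\end{maintheorem}

We call a matroid \textbf{near-paving} if it satisfies 1 and 2. Its rank function differs from that of the uniform matroid $U_{r,n}$ by at most one, and only on sets of size $r-1$, $r$, or $r+1$.

\begin{corollary}\label{cor:conn}
Almost every matroid has a paving truncation and is $(\min(r,n-r)-2)$-connected. Its girth and its Tutte connectivity are at least $(\frac12-o(1))n$.
\end{corollary}

\topic{Asymmetry.} The structure given by Theorem \ref{thm:A} is enough to settle the second conjecture.

\begin{maintheorem}\label{thm:B}
Almost every matroid is asymmetric.
\end{maintheorem}

\topic{Valuations on a typical matroid.} For a near-paving matroid $M$, let $\nu_0(M)$ be the number of non-bases, $\nu_-(M)$ the number of circuits of size $r-1$, and $\nu_+(M)$ the number of hyperplanes of size $r+1$. Let $\nu_\pm(M)$ be the number of pairs $C\subset H$ formed by such a circuit and such a hyperplane.

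\begin{maintheorem}\label{thm:C}
Let $f$ be a valuative invariant of matroids of rank $r$ on $[n]$, with values in a $\mathbb Q$-vector space, where $2\le r\le n-2$. There are vectors $f_0,f_-,f_+,f_\pm$ such that
\[
f(M)=f(U_{r,n})+\nu_0(M)f_0+\nu_-(M)f_-+\nu_+(M)f_++\nu_\pm(M)f_\pm
\]
for every near-paving $M$. Thus, for almost every matroid, its size, its rank, and these four numbers determine all its valuative invariants.
\end{maintheorem}

For comparison, the space of $\mathbb Q$-valued valuative invariants in rank $r$ has dimension $\binom nr$ \cite{DF}.

\topic{The method.} We replace one cluster $\Gamma$ of a matroid by a random set $I\subseteq\Gamma$ of pairwise non-adjacent sets. This gives another matroid. The rest of the matroid has no non-basis adjacent to $\Gamma$. Consequently, anyone who knows part of $\Gamma$ can recognize the nearby members of $I$, and these point to further parts of $\Gamma$. We choose $I$ so that this exploration recovers all of $\Gamma$ from a short message, much shorter than the entropy of $I$. A matroid with a large cluster is then outnumbered by the matroids that it produces.

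\subsection{Related work}

Knuth \cite{Knuth} and Graham and Sloane \cite{GS} gave the standard lower bounds for $m(n)$ by counting sparse paving matroids. Bansal, Pendavingh, and van der Pol \cite{BPP} matched the logarithm of this bound within a factor of $2+o(1)$, using compressed descriptions of matroids. Pendavingh and van der Pol \cite{PP1} then proved that $\log m(n)$ is asymptotic to the logarithm of the number of sparse paving matroids. In \cite{PP2} they proved that almost every matroid has few non-bases, girth $\Omega(\log n)$, and connectivity $\Omega(\sqrt{\log n})$. Our argument starts from their bound on non-bases. The graph of non-bases, its components, and the idea of trading dependent sets for circuit-hyperplanes all come from this line of work.

These papers describe a whole matroid at once, with an error term that is exponentially large in $n$. A circuit of size $k$ affects a fraction of about $2^{-k}$ of the $r$-sets, and this is why they detect circuits only up to size $O(\log n)$. We alter a single cluster and keep the rest of the matroid, in the manner of Peierls's argument in statistical mechanics \cite{Peierls}. The new ingredient is the exploration that makes this alteration reversible.

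Pendavingh and van der Pol \cite{PP3} proved that almost every sparse paving matroid is asymmetric, and that the automorphism group of almost every matroid is trivial or generated by one transposition. Theorem \ref{thm:B} removes the transposition. Its last step adapts their idea of breaking a symmetry by inserting circuit-hyperplanes.

\subsection{Outline}

Section \ref{sec:background} collects the background. Section \ref{sec:heavy} sorts the circuits and hyperplanes of a cluster by how many non-bases they account for. Section \ref{sec:explore} describes the exploration, and Section \ref{sec:count} constructs the random set $I$ and proves our main estimate. Sections \ref{sec:paving}, \ref{sec:asym}, and \ref{sec:val} prove Theorems \ref{thm:A}, \ref{thm:B}, and \ref{thm:C}.

\section{Background}\label{sec:background}

We follow the matroid terminology of \cite{Oxley}, and write $Y+f$ and $Y-e$ for adding and removing an element. Until the end of Section \ref{sec:asym}, $n$ is larger than an absolute constant. We make no attempt to optimize constants.

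\subsection{Known asymptotic results}

We use three results about almost all matroids.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
\item \cite{LOSW} For each $\epsilon>0$, almost every matroid has rank between $(\frac12-\epsilon)n$ and $(\frac12+\epsilon)n$.
\item \cite{PP2} There is a constant $c$ such that almost every matroid has at most $c\,\frac{\log^3n}{n}\binom nr$ non-bases, where $r$ is its rank.
\item \cite{PP3} The automorphism group of almost every matroid is trivial or generated by a transposition.
\end{enumerate}
\end{theorem}

\begin{definition}
Let $g$ be an integer with $\frac12\log n\le g\le n$. A matroid on $[n]$ is \textbf{$g$-tame} if its rank $r$ satisfies $0.4n\le r\le0.6n$ and all its circuits and cocircuits have at least $g$ elements.
\end{definition}

The dual of a $g$-tame matroid is $g$-tame.

\begin{corollary}\label{cor:tame}
Almost every matroid is $\lceil\frac12\log n\rceil$-tame.
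\end{corollary}

\begin{proof}
Suppose $r\ge0.4n$. A circuit of size $k<\frac12\log n$ is contained in a fraction at least $3^{-k}\ge n^{-0.8}$ of the $r$-sets. Now apply Theorem \ref{thm:known}.1 and \ref{thm:known}.2 to the matroid and to its dual.
\end{proof}

\subsection{Clusters}

Let $M$ be a matroid of rank $r$ on $[n]$, with $0<r<n$. We call the $r$-subsets of $[n]$ \textbf{vertices}, since they are the vertices of the hypersimplex. Distances are measured in the adjacency graph of all vertices. A set of vertices is \textbf{stable} if no two of its members are adjacent.

\topic{Blocks.} A \textbf{block} of $M$ is a circuit $C$ with $|C|\le r$ or a hyperplane $H$ with $|H|\ge r$. A circuit-hyperplane counts as two blocks, one of each type. The \textbf{excess} of a block is
\[
\ex(C)=r-|C|,\qquad \ex(H)=|H|-r.
\]
A circuit \textbf{covers} the vertices that contain it, and a hyperplane \textbf{covers} the vertices that it contains. The vertices covered by a block are non-bases and form a connected set. They therefore lie in one cluster $\Gamma$, and we speak of a block \textbf{of} $\Gamma$. Every non-basis is covered by a block of each type.

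\topic{Simplices.} An \textbf{upper simplex} is a non-spanning $(r+1)$-set, and its vertices are its $r$-subsets. A \textbf{lower simplex} is a dependent $(r-1)$-set, and its vertices are the $r$-sets that contain it. The vertices of a simplex are pairwise adjacent non-bases.

\topic{Shallow and thin vertices.} A non-basis $Y$ is \textbf{shallow} if it has rank $r-1$. It is then covered by exactly one circuit $C(Y)$ and exactly one hyperplane $H(Y)$. For $e\in Y$ and $f\notin Y$,
\begin{equation}\label{eq:nbrs}
Y-e+f\text{ is a non-basis}\quad\Longleftrightarrow\quad e\notin C(Y)\ \text{ or }\ f\in H(Y).
\end{equation}
Indeed, if $e\in C(Y)$ then $Y-e$ is a basis of $H(Y)$. In the first case of \eqref{eq:nbrs}, $Y-e$ is a lower simplex. In the second, $Y+f$ is an upper simplex.

A shallow vertex $Y$ is \textbf{thin} if both $C(Y)$ and $H(Y)$ have excess at most $2$. By \eqref{eq:nbrs}, a thin vertex is adjacent to at most $2r+2(n-r)=2n$ non-bases. We write $W(\Gamma)$ for the set of thin vertices of a cluster $\Gamma$.

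\topic{Duality.} Taking complements identifies the clusters of $M$ with those of its dual. It exchanges the two types of blocks and the two types of simplices, and it preserves excess, shallowness, and thinness. We use this symmetry throughout.

\subsection{Relaxing a cluster}

\begin{lemma}\label{lem:relax}
Let $D$ be a union of clusters of $M$. Let $I$ be a stable set, none of whose members lies in $D$ or is adjacent to a member of $D$. Then $D\cup I$ is the set of non-bases of a matroid of rank $r$.
\end{lemma}

\begin{proof}
Some vertex lies outside $D\cup I$: take a basis of $M$ if $I$ is empty, and a neighbor of a member of $I$ otherwise. Let $B,B'\notin D\cup I$ be vertices and let $e\in B\setminus B'$. Suppose that $B-e+f\in D\cup I$ for every $f\in B'\setminus B$. There are at least two such $f$, since otherwise $B-e+f=B'$. The vertices $B-e+f$ are pairwise adjacent, so none is in $I$, and they lie in one cluster $\Gamma\subseteq D$.

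The vertex $B$ is adjacent to $\Gamma$ and not in it, so $B$ is a basis of $M$. The hyperplane $\cl(B-e)$ contains $B'\setminus B$ and $B\cap B'$, so it covers $B'$. It is a block of $\Gamma$, which gives the contradiction $B'\in\Gamma$.
\end{proof}

In particular, for a cluster $\Gamma$ and a stable set $I\subseteq\Gamma$, we may replace $\Gamma$ by $I$ and keep the other clusters. We denote the resulting matroid by $M_{\Gamma\to I}$.

\begin{lemma}\label{lem:stable}
Let $i(A)$ be the number of stable subsets of a set $A$ of vertices.
\begin{enumerate}
\item \cite{GS} We have $\log i(A)\ge|A|/n$.
\item If each member of $A$ has at most $2n$ neighbors in $A$, then $\log i(A)\ge\lfloor|A|/6n\rfloor\log n$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Color each vertex by the sum of its elements modulo $n$. The color classes are stable, and one of them contains at least $|A|/n$ members of $A$.

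2. Let $u=\lfloor|A|/6n\rfloor$, which we may assume positive. Choose $u$ distinct non-adjacent members of $A$ one at a time. Each choice excludes at most $3n$ members, so there are always at least $|A|/2$ options. Hence $i(A)\ge(|A|/2)^u/u!\ge(|A|/2u)^u\ge n^u$.
\end{proof}

\section{Heavy blocks and light vertices}\label{sec:heavy}

In this section $M$ is $g$-tame. The \textbf{weight} $\wt(\beta)$ of a block $\beta$ is the number of shallow vertices that it covers.

\begin{lemma}\label{lem:weight}
A block of excess $j\ge1$ has weight at least $\binom{g+j}{j}$. If it is a hyperplane $H$, and $z$ elements of $H$ lie in circuits of $M|H$, then
\[
\wt(H)\ge\frac zj\binom{g+j-1}{j-1}.
\]
\end{lemma}

\begin{proof}
By duality it suffices to consider a hyperplane $H$. The matroid $Q=(M|H)^*$ has rank $j+1$ and has $z$ non-loops. The shallow vertices in $H$ are the complements of the independent $j$-sets of $Q$. Each cocircuit of $Q$ has at least $g$ elements, so a flat of $Q$ of rank $i\le j$ misses at least $g+j-i$ elements. Choosing an independent set one element at a time gives at least $(g+j)(g+j-1)\cdots(g+1)/j!$ such sets. The first factor may be replaced by $z$.
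\end{proof}

\begin{definition}
Put $\theta=n\log^{3/2}n$. A block $\beta$ is \textbf{heavy} if $\wt(\beta)\ge\theta\,(\ex(\beta)+1)$. A non-basis is \textbf{light} if no heavy block covers it.
\end{definition}

A shallow vertex is covered by exactly two blocks. So for every cluster $\Gamma$,
\begin{equation}\label{eq:heavycost}
\sum_{\beta\text{ heavy block of }\Gamma}(\ex(\beta)+1)\le\frac{2|\Gamma|}{\theta}.
\end{equation}
A block of excess $j\ge n/10$ is heavy, because its weight is at least $\binom{j+4}{4}\ge(j+1)^4/24$. In particular,
\begin{equation}\label{eq:small}
\text{every circuit with at most $0.3n$ elements is heavy.}
\end{equation}

The next lemma says that a light vertex lies only in very simple blocks.

\begin{lemma}\label{lem:light}
Let $Z$ be a light vertex.
\begin{enumerate}
\item If a hyperplane $H$ covers $Z$, then $\ex(H)\le2$. If $\ex(H)=2$, then for each $f\in H\setminus Z$ there is a heavy circuit $C$ with $f\in C\subseteq Z+f$.
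\item If a circuit $C$ covers $Z$, then $\ex(C)\le2$. If $\ex(C)=2$, then for each $e\in Z\setminus C$ there is a heavy hyperplane that contains $Z-e$ but not $e$.
\end{enumerate}
In particular, a shallow light vertex is thin.
\end{lemma}

\begin{proof}
The two statements are dual, so we prove the first. Let $j=\ex(H)$, and let $z$ and $Q$ be as in Lemma \ref{lem:weight} and its proof. The vertex $Z$ contains a circuit, which is not heavy. So $z>0.3n$ by \eqref{eq:small}.

The numbers $a_j=\binom{g+j-1}{j-1}/(j(j+1))$ satisfy $a_{j+1}/a_j=(g+j)/(j+2)\ge1$ and $a_3\ge g^2/24$. If $j\ge3$, Lemma \ref{lem:weight} gives
\[
\wt(H)\ge z\,a_j\,(j+1)\ge\frac{0.3\,n\,g^2}{24}(j+1)\ge\theta\,(j+1),
\]
because $g\ge\frac12\log n$. Since $H$ is not heavy, we conclude that $j\le2$.

Suppose $j=2$. Then $Q$ has rank $3$, and it has $\wt(H)<3\theta$ independent pairs. Let $T$ be the complement in $H$ of a largest rank one flat of $Q$. Each non-loop of $Q$ is in at least $|T|$ independent pairs. So $z|T|/2<3\theta$, and $|T|<20\log^{3/2}n$. By \eqref{eq:small}, every circuit of $M$ inside $T$ is heavy. Hence $T\cap Z$ is independent in $M$.

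The nullity of $T$ in $M$ is $\rk_Q(H)-\rk_Q(H\setminus T)=2$. Since $|H\setminus Z|=2$, it follows that $H\setminus Z\subseteq T$ and that $T\cap Z$ is a basis of $T$. Thus each $f\in H\setminus Z$ forms a circuit with a subset of $T\cap Z$, and this circuit is heavy.
\end{proof}

\begin{corollary}\label{cor:hyp}
Let $U$ be an upper simplex with a light vertex $Z$. Then $U$ has rank $r-1$, so it lies in a unique hyperplane $H$. Either $H=U$, or $H=U+f$ and there is a heavy circuit $C$ with $f\in C\subseteq Z+f$. This circuit covers a neighbor of $Z$.

Dually, a lower simplex with a light vertex contains a unique circuit.
\end{corollary}

\begin{proof}
Let $H$ be a hyperplane containing $U$. By Lemma \ref{lem:light}.1, either $H=U$, or $H=U+f$ with $f$ and $C$ as stated. In both cases $H=\cl(U)$. Finally, $C$ covers $Z+f-y$ for any $y\in Z\setminus C$, and such a $y$ exists because $|C|\le r$ and $f\in C$.
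\end{proof}

Call a lower simplex \textbf{loose} if it has a light vertex and lies in no heavy hyperplane. Dually, an upper simplex is \textbf{loose} if it has a light vertex and contains no heavy circuit.

\begin{lemma}\label{lem:loose}
At most $6|W(\Gamma)|/n$ loose simplices have their vertices in a given cluster $\Gamma$.
\end{lemma}

\begin{proof}
Let $X$ be a loose lower simplex with a light vertex $Z=X+e$. If $X$ contained a circuit of excess $2$, then Lemma \ref{lem:light}.2 would put $X$ in a heavy hyperplane. So $X$ is itself a circuit, and it is not heavy. The flat $\cl(X)$ has rank $r-2$, so it is a proper subset of a hyperplane covering $Z$. Hence $|\cl(X)|\le r+1$.

For each $b\notin\cl(X)$, the vertex $X+b$ is shallow. Its circuit is $X$ and its hyperplane contains $X$, so neither is heavy. Thus $X+b$ is light, and so it is thin. We have found at least $n-r-1\ge n/3$ thin vertices whose circuit is $X$. There are therefore at most $3|W(\Gamma)|/n$ loose lower simplices. The same holds for upper simplices, by duality.
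\end{proof}

\section{Exploring a cluster}\label{sec:explore}

Fix a $g$-tame matroid $M$, a cluster $\Gamma$, and a \textbf{root} $Y_0\in\Gamma$. A \textbf{list} is a set $\cP$ of blocks of $\Gamma$ that includes all the heavy ones and at least one block covering $Y_0$. Its \textbf{cost} is $\sum_{\beta\in\cP}(\ex(\beta)+1)$. For a set $\cK$ of blocks, let $S(\cK)$ be the set of vertices that they cover.

\begin{definition}\label{def:closure}
Let $\cP$ be a list and let $I\subseteq\Gamma$ be stable. The \textbf{closure} $\langle\cP,I\rangle$ is the smallest set $\cK$ of blocks of $\Gamma$ that obeys the following rules.
\begin{enumerate}
\item[(R1)] If $\beta\in\cP$ covers a vertex within distance $2$ of $S(\cK)\cup\{Y_0\}$, then $\beta\in\cK$.
\item[(R2)] Suppose that an $(r+1)$-set $U$ contains a circuit $C\in\cK$ and a member of $S(\cK)\cup I$ that $C$ does not cover. If $U$ has a light vertex, then the hyperplane containing $U$ is in $\cK$.
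\item[(R2$^*$)] Suppose that an $(r-1)$-set $X$ lies in a hyperplane $H\in\cK$ and in a member of $S(\cK)\cup I$ that $H$ does not cover. If $X$ has a light vertex, then the circuit contained in $X$ is in $\cK$.
\end{enumerate}
We say that $(\cP,I)$ \textbf{generates} $\Gamma$ if $S(\langle\cP,I\rangle)=\Gamma$.
\end{definition}

These rules make sense because of the following observation:
\begin{equation}\label{eq:detect}
\text{if $C$ is a circuit, $x\in C\subseteq U$, and $U-x$ is a non-basis, then $U$ is an upper simplex.}
\end{equation}
Indeed, $x\in\cl(U-x)$. The hyperplane in (R2) is then unique by Corollary \ref{cor:hyp}. The same applies to (R2$^*$). The rules are monotone, so the closure exists and can only grow when $\cP$ or $I$ grows.

\begin{proposition}\label{prop:decode}
Fix a matroid $N$ of rank $r$, a vertex $Y_0$, and numbers $s,\ell\ge1$. At most $n^{8\ell}e^{s/n^2}$ $g$-tame matroids $M$ have the following property: $Y_0$ lies in a cluster $\Gamma$ of $M$ of size $s$, and $\Gamma$ is generated by a pair $(\cP,I)$, where $\cP$ has cost at most $\ell$ and $M_{\Gamma\to I}=N$.
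\end{proposition}

\begin{proof}
We describe a procedure that recovers $M$ from $N$, $Y_0$, and some messages, and then we count the possible messages. The procedure keeps a set $\cK$ of blocks, initially empty, and repeats two moves. It breaks all ties by a fixed ordering.

\smallskip
\emph{Reading.} If some vertex of $S(\cK)\cup\{Y_0\}$ has not been visited, visit one such vertex $Y$ and receive a message. The message consists of the blocks in $\cP\setminus\cK$ that cover a vertex within distance $2$ of $Y$. It gives the type of each block and says whether it is heavy. Add these blocks to $\cK$.

\smallskip
\emph{Deducing.} If all these vertices have been visited, apply an instance of (R2) or (R2$^*$) that adds a new block. If there is none, stop.

\smallskip
We must check that deducing needs no further information about $M$, $\cP$, or $I$. By duality it suffices to consider (R2). A block added by deducing covers a light vertex, so it is not heavy. Hence the procedure knows which blocks of $\cK$ are heavy. When it is deducing, $\cK$ contains every heavy block of $\Gamma$ that covers a vertex within distance $2$ of $S(\cK)$. Let $U$ be an $(r+1)$-set containing a circuit $C\in\cK$. Some $r$-subset of $U$ contains $C$, so all $r$-subsets of $U$ are within distance $1$ of $S(\cK)\subseteq\Gamma$.

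$\bullet$ No other cluster of $M$ has a member within distance $1$ of $\Gamma$. So an $r$-subset of $U$ is in $I$ if and only if it is a non-basis of $N$. The procedure can therefore test the first hypothesis of (R2).

$\bullet$ If that hypothesis holds, every heavy block covering a vertex of $U$ is in $\cK$. So the procedure can tell whether $U$ has a light vertex.

$\bullet$ If $U$ has a light vertex, the hyperplane containing $U$ is
\[
U\cup\{f\notin U:\ f\in C'\subseteq U+f\text{ for some circuit }C'\in\cK\}.
\]
This set is contained in $\cl(U)$. It is all of $\cl(U)$ by Corollary \ref{cor:hyp}, because the heavy circuit found there covers a vertex within distance $2$ of $S(\cK)$.

\smallskip
The procedure only applies the three rules, and it stops when none of them adds a block. So it ends with $\cK=\langle\cP,I\rangle$ and $S(\cK)=\Gamma$. The non-bases of $M$ are those of $N$ together with $\Gamma$. Thus $M$ is determined by the sequence of messages.

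There are $s$ visits, and at most $\ell$ of them carry a nonempty message. The number of choices for this set of visits is at most
\[
\sum_{i\le\ell}\binom si\le n^{2\ell}\sum_i\binom si n^{-2i}\le n^{2\ell}e^{s/n^2}.
\]
A block $\beta$ announced at $Y$ differs from $Y$ in at most $\ex(\beta)+4$ elements. Record these elements, followed by one of eight symbols that gives the type of $\beta$, whether it is heavy, and whether it ends its message. Each block is announced at most once. So the nonempty messages together form a word of length at most $5\ell$ in $n+8$ letters, and there are at most $(n+9)^{5\ell}\le n^{6\ell}$ such words.
\end{proof}

\section{Counting matroids with a large cluster}\label{sec:count}

The following estimate is the source of all our results.

\begin{theorem}\label{thm:estimate}
Fix $r$, $g$, a vertex $Y_0$, and integers $s\ge1$ and $w\ge0$. The number of $g$-tame matroids of rank $r$ in which $Y_0$ lies in a cluster $\Gamma$ with $|\Gamma|=s$ and $|W(\Gamma)|=w$ is at most
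\[
m(n,r)\cdot n^{25}\cdot2^{-s/3n}\cdot(g/2)^{-w/13n}.
\]
\end{theorem}

To prove it, we fix such a matroid $M$ and construct a random pair $(\cP,I)$ that generates $\Gamma$. We need $\cP$ to be cheap and $I$ to have large entropy.

\subsection{A random generating set}

Start with $I=\emptyset$ and with $\cP$ equal to the set of heavy blocks of $\Gamma$. If $Y_0$ is light, add to $\cP$ one block covering $Y_0$; its excess is at most $2$ by Lemma \ref{lem:light}. At each stage we write $\cK=\langle\cP,I\rangle$ and $S=S(\cK)$, so that $Y_0\in S$. We will maintain the following condition:
\begin{equation}\label{eq:inv}
\text{$I$ is stable, and $S$ contains $I$ and all neighbors in $\Gamma$ of members of $I$.}
\end{equation}
By (R1), every vertex of $\Gamma\setminus S$ that is adjacent to $S$ is light.

While $S\ne\Gamma$, use a fixed ordering to select adjacent vertices $Y\in S$ and $Y'\in\Gamma\setminus S$, and a block of $\cK$ that covers $Y$. We describe the next step when this block is a circuit $C$. When it is a hyperplane, we take the dual step.

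The circuit $C$ does not cover $Y'$, so $U=Y\cup Y'$ is an upper simplex by \eqref{eq:detect}. Its vertex $Y'$ is light. Hence $U$ lies in a unique hyperplane $H$, and $\ex(H)\le2$. We have $H\notin\cK$, because $Y'\notin S$. Call the vertices
\[
U-x,\qquad x\in C,
\]
the \textbf{candidates}. There are at least $g$ of them. None lies in $S\cup I$, or else (R2) would put $H$ in $\cK$. They are adjacent to $Y$, so they are light. They span $H$, so they are shallow, and hence thin. Call a candidate \textbf{good} if it is not a vertex of a loose lower simplex.

\begin{enumerate}
\item[(a)] If at least half of the candidates are good, choose a good one uniformly at random and add it to $I$.
\item[(b)] Otherwise, add $H$ to $\cP$.
\end{enumerate}
The hyperplane $H$ now enters $\cK$, by (R2) in case (a) and by (R1) in case (b). So $S$ grows, and the process ends with $S=\Gamma$.

\begin{lemma}
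Each step preserves \eqref{eq:inv}.
\end{lemma}

\begin{proof}
Only a step of type (a) needs checking. Let $Z$ be the chosen candidate. It was not in $S$, so it is not adjacent to an earlier member of $I$. After the step, $Z$ and all other vertices covered by $H=H(Z)$ are in $S$.

By \eqref{eq:nbrs}, any other neighbor of $Z$ in $\Gamma$ is a vertex of a lower simplex $X=Z-e$. Since $Z$ is light and good, $X$ lies in a heavy hyperplane $H'$. This hyperplane does not cover $Z$, but it covers some vertex of $X$. So $H'\in\cK$ by (R1). Now (R2$^*$) applies to $X$, $H'$, and $Z$. It puts the circuit contained in $X$ into $\cK$, so all vertices of $X$ are in $S$.
\end{proof}

\begin{lemma}\label{lem:cost}
The final list $\cP$ has cost at most
\[
\ell:=\frac{2s}{\theta}+\frac{144\,w}{ng}+3.
\]
\end{lemma}

\begin{proof}
Consider a step of type (b), in the notation above. Charge it to each loose lower simplex $X$ that has a candidate as a vertex. Such an $X$ is contained in $U$, so it has at most two candidates as vertices. More than $g/2$ candidates are not good, so at least $g/4$ simplices are charged.

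We claim that no simplex $X$ is charged more than twice. After the first charge, $\cK$ has a hyperplane $H_1$ containing $X$. At the second charge, a light vertex of $X$ passes from outside $S$ into $S$. It is not covered by $H_1$, since it was outside $S$. So (R2$^*$) applies, and all vertices of $X$ enter $S$. From then on none of them can be a candidate.

The dual steps charge loose upper simplices in the same way. By Lemma \ref{lem:loose}, the number of steps of type (b) is at most $2\cdot(6w/n)\cdot(4/g)=48w/ng$. Each of them adds at most $3$ to the cost. The initial cost is at most $2s/\theta+3$, by \eqref{eq:heavycost}.
\end{proof}

Let $I_0$ be the stable set at the end of this process, and let $\Gamma'$ be the set of vertices of $\Gamma$ at distance at least $2$ from $I_0$. Choose a stable subset $I_1$ of $\Gamma'$ uniformly at random, and put $I=I_0\cup I_1$. Then $I$ is stable, and $(\cP,I)$ generates $\Gamma$ by monotonicity.

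\begin{lemma}\label{lem:entropy}
Let $\lambda=\log(g/2)$. Every possible value of $I$ has a probability $p$ that satisfies
\[
-\log p\ \ge\ \frac{s}{2n}+\frac{\lambda w}{12n}-\log n.
\]
\end{lemma}

\begin{proof}
Given $M$ and $Y_0$, the set $I$ determines the whole run. Indeed, the candidates in a step are pairwise adjacent, so the one chosen in a step of type (a) is the only one that belongs to $I$. Let $t=|I_0|$. Each of the $t$ random steps had at least $g/2$ options, so
\[
-\log p\ge\lambda t+\log i(\Gamma').
\]
The members of $I_0$ are thin, so $|\Gamma\setminus\Gamma'|\le3nt$. Note that $3\le\lambda\le\log n$. Lemma \ref{lem:stable}.1 gives
\[
-\log p\ge\lambda t+\frac{s-3nt}{n}\ge\frac sn.
\]
Lemma \ref{lem:stable}.2, applied to $W(\Gamma)\cap\Gamma'$, gives
\[
-\log p\ge\lambda t+\lambda\left(\frac{w-3nt}{6n}-1\right)\ge\frac{\lambda w}{6n}-\log n.
\]
Take the average of these two bounds.
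\end{proof}

\subsection{The double count}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
Let $\mathcal M$ be the set of matroids to be counted. For $M\in\mathcal M$ and a matroid $N$ of rank $r$, let $p(M,N)$ be the probability that the construction above gives $M_{\Gamma\to I}=N$. For fixed $M$, the matroid $M_{\Gamma\to I}$ determines $I$. So Lemma \ref{lem:entropy} bounds each $p(M,N)$. For fixed $N$, Proposition \ref{prop:decode} and Lemma \ref{lem:cost} bound the number of $M$ with $p(M,N)>0$. Therefore
\[
|\mathcal M|=\sum_N\sum_{M\in\mathcal M}p(M,N)\le m(n,r)\cdot n^{8\ell}e^{s/n^2}\cdot n\,2^{-s/2n-\lambda w/12n}.
\]
Using $\theta=n\log^{3/2}n$ and $g\ge\frac12\log n$, we find
\[
\log\left(n^{8\ell}e^{s/n^2}\right)\le\left(\frac{16}{\sqrt{\log n}}+\frac2n\right)\frac sn+2304\,\frac wn+24\log n.
\]
For large $n$, the coefficient of $s/n$ is at most $\frac12-\frac13$. Also $\lambda\ge\log\log n-2$ tends to infinity, so $2304\le(\frac1{12}-\frac1{13})\lambda$. This proves the theorem.
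\end{proof}

\section{Almost every matroid is near-paving}\label{sec:paving}

We apply Theorem \ref{thm:estimate} twice. The first application raises the girth from logarithmic to linear, and this makes the second application stronger.

\begin{proof}[Proof of Theorem \ref{thm:A}]
For each $r$ there are at most $2^{3n}$ choices for $(Y_0,s,w)$. By Theorem \ref{thm:estimate}, the number of $g$-tame matroids having a cluster with
\begin{equation}\label{eq:threshold}
\frac{|\Gamma|}{3n}+\frac{|W(\Gamma)|\log(g/2)}{13n}\ge4n
\end{equation}
is at most $n^{25}2^{-n}m(n)$.

First take $g=\lceil\frac12\log n\rceil$. By Corollary \ref{cor:tame}, almost every matroid is $g$-tame and has only clusters of size less than $12n^2$. A block of excess at least $3$ covers at least $\binom{\min(r,n-r)+3}{3}>12n^2$ vertices. So in such a matroid all blocks have excess at most $2$. It follows that every shallow vertex is thin, that circuits have at least $r-2$ elements, and that cocircuits have at least $n-r-2$ elements. In particular, the matroid is $\lceil n/3\rceil$-tame.

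Now take $g=\lceil n/3\rceil$, so that $\log(g/2)\ge\frac{13}{15}\log n$. By \eqref{eq:threshold}, in almost every matroid
\begin{equation}\label{eq:fewshallow}
\text{each cluster has fewer than $60\,n^2/\log n$ shallow vertices.}
\end{equation}
By Lemma \ref{lem:weight}, a block of excess $2$ covers at least $\binom{g+2}2\ge n^2/18$ shallow vertices. So every block has excess at most $1$. This is Part 1.

Suppose that a vertex $Z$ has rank at most $r-2$. By Part 1 its rank is exactly $r-2$, and it contains a circuit $C$ with $|C|\ge r-1$. Its closure is a proper subset of a hyperplane, which has at most $r+1$ elements. So $Z$ is a flat. Then the vertices $Z-e+f$ with $e\in C$ and $f\notin Z$ are shallow neighbors of $Z$. There are at least $(r-1)(n-r)$ of them, contradicting \eqref{eq:fewshallow}. This proves Part 2. All non-bases are now shallow, so Part 3 is \eqref{eq:fewshallow}.
\end{proof}

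\begin{proof}[Proof of Corollary \ref{cor:conn}]
Let $M$ be near-paving. Its truncation has rank $r-1$ and has no circuit of size less than $r-1$, so it is paving. Put $\rho=\min(r,n-r)$, and consider a partition $[n]=A\sqcup B$ with $|A|\le|B|$. If $|A|\le\rho-2$, then $A$ is independent and $B$ is spanning, so $\rk A+\rk B-r=|A|$. Otherwise
\[
\rk A+\rk B-r\ge\min(|A|,r)+\min(|B|,r)-r-2\ge\rho-3.
\]
Hence $M$ has no $k$-separation with $k\le\rho-3$. The last assertion follows from Theorem \ref{thm:known}.1.
\end{proof}

The same estimate shows that nearly all clusters are much smaller than Theorem \ref{thm:A} allows. Call a cluster \textbf{large} if it has at least $400n$ vertices.

\begin{proposition}\label{prop:tail}
In almost every matroid, at most $\binom nr/n^3$ vertices lie in large clusters.
\end{proposition}

\begin{proof}
A near-paving matroid with $0.4n\le r\le0.6n$ is $\lceil n/3\rceil$-tame, and all its non-bases are thin. By Theorem \ref{thm:estimate}, the number of these matroids in which a given vertex lies in a large cluster is at most
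\[
m(n,r)\,n^{25}\sum_{s\ge400n}(n/6)^{-s/13n}\le m(n,r)\,n^{26}\,(n/6)^{-400/13}\le m(n,r)\,n^{-4}.
\]
By Markov's inequality, at most $m(n,r)/n$ of them have more than $\binom nr/n^3$ such vertices. Now sum over $r$, and use Theorem \ref{thm:A} and Theorem \ref{thm:known}.1.
\end{proof}

\begin{remark}
We have not excluded circuits of size $r-1$. The smallest cluster that such a circuit can produce is a single lower simplex. It has only $n-r+2$ stable subsets, while there are $\binom n{r-1}$ places to put it, so our count says nothing about it. Excluding these circuits is exactly what remains of the paving conjecture.
\end{remark}

\section{Asymmetry}\label{sec:asym}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:known}.3, we only need to exclude transpositions. Fix $r$ with $0.4n\le r\le0.6n$, and fix distinct elements $a,b\in[n]$. Let $\mathcal M$ be the set of near-paving matroids of rank $r$ that satisfy the conclusions of Theorem \ref{thm:known}.2 and Proposition \ref{prop:tail}, and that are invariant under exchanging $a$ and $b$. We will show that
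\begin{equation}\label{eq:asym}
|\mathcal M|\le m(n,r)\cdot n^{O(\log^4n)}\Big/\binom nr.
\end{equation}
Since $\binom nr$ is exponentially large in $n$, summing over $r$, $a$, and $b$ then proves the theorem.

Let $V$ be the set of vertices that contain $a$ but not $b$, so $|V|\ge\binom nr/5$. Let $M\in\mathcal M$. Since $M$ is near-paving, each non-basis is a vertex of at most one upper simplex and at most one lower simplex. Each simplex has at least $0.4n$ vertices. Consequently,
\begin{equation}\label{eq:simplices}
\text{a union of clusters with $d$ vertices carries at most $5d/n$ simplices.}
\end{equation}

\smallskip
\emph{Most vertices of $V$ are near few clusters.} If $Y\in V$ is a non-basis, then so is its neighbor $Y-a+b$. By \eqref{eq:nbrs}, either $Y-a$ is a lower simplex or $Y+b$ is an upper simplex, and this simplex determines $Y$. By \eqref{eq:simplices} and Theorem \ref{thm:known}.2, $V$ therefore contains $O(n^{-2}\log^3n)\binom nr$ non-bases. On average over $Z\in V$, only $O(\log^3n)$ of them are within distance $1$ of $Z$.

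The neighbors of $Z$ outside $V$ either contain $Z-a$ or are contained in $Z+b$. Each of these two families consists of pairwise adjacent vertices, so it meets at most one cluster. Moreover, by Proposition \ref{prop:tail}, at most $\binom nr/n$ vertices are within distance $1$ of a large cluster. By Markov's inequality, at least half of the vertices $Z\in V$ are \textbf{suitable}: at most $\log^4n$ clusters come within distance $1$ of $Z$, and none of these is large.

\smallskip
\emph{Breaking the symmetry.} Given $M$ and a suitable $Z$, remove the clusters that come within distance $1$ of $Z$, and then make $Z$ a non-basis. By Lemma \ref{lem:relax} this gives a matroid $N$. Every non-basis of $M$ in $V$ has a neighbor in its cluster. So $Z$ is the only member of $V$ that forms a cluster of $N$ by itself, and $N$ determines $Z$.

To recover $M$, it remains to name the removed clusters. By \eqref{eq:nbrs} and \eqref{eq:simplices}, each is either a single vertex or the union of the vertex sets of at most $2000$ simplices. It is connected and comes within distance $1$ of $Z$. So each of these simplices differs from $Z$ in a bounded number of elements. There are thus $n^{O(1)}$ possibilities for each removed cluster, and $n^{O(\log^4n)}$ possibilities for all of them.

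There are at least $|\mathcal M|\binom nr/10$ pairs $(M,Z)$, and each $N$ arises from at most $n^{O(\log^4n)}$ of them. This proves \eqref{eq:asym}.
\end{proof}

\section{Valuations on almost all matroids}\label{sec:val}

An ordering $x_1,\dots,x_n$ of $[n]$ gives the $0/1$ sequence whose $i$th term is
\[
\rk\{x_1,\dots,x_i\}-\rk\{x_1,\dots,x_{i-1}\}.
\]
Derksen's invariant $\mathcal G(M)$ \cite{Derksen} is the formal sum of these sequences over all $n!$ orderings. We use its universal property.

\begin{theorem}\cite{DF}\label{thm:DF}
Every valuative invariant of matroids of rank $r$ on $[n]$, with values in a $\mathbb Q$-vector space, is a linear function of $\mathcal G$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:C}]
In a near-paving matroid, the first $r-2$ elements of any ordering are independent and the first $r+2$ are spanning. So the sequence of an ordering depends only on the ranks of its initial segments $X\subset Y\subset U$ of sizes $r-1$, $r$, and $r+1$. Each such chain comes from $(r-1)!\,(n-r-1)!$ orderings.

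If $Y$ is a basis, we get the sequence of the uniform matroid. Otherwise $Y$ has rank $r-1$, and we get one of four sequences, according to whether $X$ is dependent and whether $U$ is spanning. The relevant numbers of chains are as follows.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|}
\hline
Condition on the chain & Number of chains\\
\hline
$Y$ is a non-basis & $r(n-r)\,\nu_0(M)$\\
$X$ is dependent & $(n-r+1)(n-r)\,\nu_-(M)$\\
$U$ is not spanning & $(r+1)r\,\nu_+(M)$\\
$X$ is dependent and $U$ is not spanning & $2\,\nu_\pm(M)$\\
\hline
\end{tabular}
\end{center}
Each of the last three conditions implies the first. By inclusion-exclusion, $\mathcal G(M)-\mathcal G(U_{r,n})$ is a linear function of $(\nu_0,\nu_-,\nu_+,\nu_\pm)$ that depends only on $n$ and $r$. The formula follows from Theorem \ref{thm:DF}, and the last assertion follows from Theorem \ref{thm:A}.
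\end{proof}

\begin{example}
Comparing the corank-nullity expansions term by term shows that the Tutte polynomial of almost every matroid is
\[
T_M(x,y)=T_{U_{r,n}}(x,y)+(xy-x-y)\bigl(\nu_0(M)+(x-1)\,\nu_-(M)+(y-1)\,\nu_+(M)\bigr).
\]
Theorem \ref{thm:C} gives formulas of the same kind for the Kazhdan--Lusztig polynomial, the motivic zeta function, and the other valuative matroid invariants of \cite{AS}. The paving conjecture predicts that $\nu_-$, $\nu_+$, and $\nu_\pm$ almost always vanish.
\end{example}

\end{document}
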